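\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\partial}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{The Singular Set in the Stefan Problem:\\ Collisions and Finite Measure in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the singular free boundary points of the one-phase Stefan problem in $\R^n$, written as the parabolic obstacle problem
$$
\Delta u-\frac{\partial u}{\partial t}=\chi_{\{u>0\}}.
$$
We prove that the singular set is the union of two disjoint closed sets. The first is $(n-2)$-rectifiable and has locally finite $(n-2)$-dimensional parabolic Hausdorff measure. The second is a locally finite union of analytic hypersurfaces without boundary, along each of which two smooth fronts collide at a single instant.

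In particular, if the domain is simply connected and the water is connected, then the whole singular set has locally finite $(n-2)$-dimensional measure. The exponent is optimal.
\end{abstract}

\section{Introduction}
We determine the size of the singular set for solutions of
\begin{equation}\label{main}
\left\{\begin{array}{ll}
Hu:=\Delta u-u_t=\chi_{\{u>0\}},\quad u\ge0 & \textrm{ in } D\times I,\\
u_t>0 & \textrm{ in }\{u>0\}.
\end{array}\right.
\end{equation}
Here $D\subset\R^n$ is open, $n\ge2$, $I$ is an open interval and $u$ is locally bounded. This is the one-phase Stefan problem: $u_t$ is the temperature, $\Omega=\{u>0\}$ is the water and $\Lambda=\{u=0\}$ is the ice. It is the classical case of the equation $Hu=f\chi_{\{u\ne0\}}$, for which Andersson, Lindgren and Shahgholian \cite{ALS} proved the optimal regularity of $u$ and the regularity of the free boundary at low energy points. Our subject is the set $\Sigma$ of the remaining, \emph{singular}, free boundary points of \eqref{main}. These are the points where the ice has density zero.

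Two examples show what can be expected. A planar disc of ice melts to a point, and adding $n-2$ dummy variables gives a singular set of dimension $n-2$. A slab or a spherical shell of ice, heated from both sides, disappears along a whole hypersurface. We give the second phenomenon a name.

\begin{definition}\label{defcoll}
A point $(x^0,t^0)\in\Sigma$ is a \emph{collision point} if in a neighbourhood of it, after a rotation,
$$
\Lambda=\{(x',x_n,t):\ t\le t^0,\ \gamma^-(x',t)\le x_n\le\gamma^+(x',t)\},
$$
where $\gamma^\pm$ are smooth for $t\le t^0$ and analytic in $x'$, $\gamma^-<\gamma^+$ for $t<t^0$, and $\gamma^-(\cdot,t^0)\equiv\gamma^+(\cdot,t^0)$. The set of collision points is denoted by $\CC$.
\end{definition}

A collision is very rigid. One could imagine much wilder ways for a thin sheet of ice to disappear. It might be perforated by infinitely many holes, break up into filaments of infinite total length, or leave a Cantor set of singular points of positive area. Can any of this happen? Our main theorem says that it cannot.

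\begin{thm}\label{main1}
Let $u$ solve \eqref{main}. Then both $\CC$ and $\Sigma\setminus\CC$ are closed in $D\times I$. With respect to the parabolic distance, $\Sigma\setminus\CC$ is countably $(n-2)$-rectifiable and
$$
\HH^{n-2}_{\rm par}\big((\Sigma\setminus\CC)\cap F\big)<\infty\qquad\text{for every compact }F\subset D\times I .
$$
\end{thm}

No genericity and no regularity of the initial or boundary data is assumed. The second theorem shows that collisions are global events, which can be ruled out on topological grounds.

\begin{thm}\label{main2}
Let $u$ solve \eqref{main}.
\begin{itemize}
\item Every component of $\CC$ has the form $S\times\{t\}$, where $S$ is an embedded analytic hypersurface without boundary that is closed in $D$. A compact set meets only finitely many components.
\item If $D$ is simply connected and $\{u(\cdot,t)>0\}$ is connected for every $t$, then $\CC=\emptyset$. Thus $\Sigma$ itself has locally finite $\HH^{n-2}_{\rm par}$ measure.
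\end{itemize}
\end{thm}

So when ice melts in a connected body of water in $\R^3$, the singularities formed at all times have locally finite total length.

Let us place these results among earlier ones. Outside $\Sigma$ the free boundary is smooth, and analytic in space, by Caffarelli \cite{C77} and Kinderlehrer and Nirenberg \cite{KN77,KN78}; see \cite{CPS,ALS} for solutions without a sign. Blanchet \cite{Bl} and Lindgren and Monneau \cite{LM} proved that blow-ups at singular points are unique and covered $\Sigma$ by manifolds that are $C^1$ in space.

The major advance is due to Figalli, Ros-Oton and Serra \cite{FRS}. They proved that $\Sigma$ has parabolic dimension at most $n-1$ (see \cite{MR} for an extension). They also found a subset $\Sigma^\infty$, whose complement in $\Sigma$ has dimension at most $n-2$, on which $u$ has an expansion to all orders describing two fronts in contact of infinite order. Colombo \cite{Col} showed that $\Sigma^\infty$ can be taken inside one smooth $(n-1)$-dimensional manifold, with a countably $(n-2)$-rectifiable complement. These results leave two questions open. They do not say which subsets of an $(n-1)$-dimensional manifold can occur as $\Sigma^\infty$, and they do not bound the measure of the rest. Theorem \ref{main1} answers both. It may be compared with Sakai's theorem \cite{Sa} on the stationary problem in the plane, and with the theorem of Colding and Minicozzi \cite{CM} on mean convex mean curvature flow. We make no claim for solutions that change sign or are not monotone in time.

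We now sketch the proof. The difficulty is at points where $u$ is close to $\frac12x_n^2$. Let $T(r)$ be the time that has passed, at such a point, since the first hole appeared in the ice within distance $r$. We first show that $T(r)=o(r^2)$. Before the hole appears, $u$ is a sum of two solutions with flat free boundaries. We continue these separately, letting them pass through each other. The gap between the continued fronts is analytic in space, and it changes by at most $e^{-cr^2/T(r)}$ from one scale to the next. In the spirit of \cite{ALS}, we sum these errors over all scales at which $T(r)\lesssim r^{5/2}$.

Two new facts complete the argument. The first is Proposition \ref{key}. At the first scale where $T(r)\lesssim r^{5/2}$ fails, the gap must be strictly concave in some direction. This makes $u$ convex along an open family of circles, and it follows that the singular set at that place has measure $O(r^{n-2})$. The second is Proposition \ref{ucp}, a strong unique continuation property: two fronts that touch to infinite order at one point collide. Away from collisions the time at which the fronts cross therefore has finite order of vanishing, and the zero sets of its derivatives control the sum of the numbers $r^{n-2}$.

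\subsection{Notation and assumptions}
$$
\begin{array}{ll}
X=(x,t),\ Y=(y,t_Y),\ x=(x',x_n) & \text{- points of $\R^n\times\R$ and of $\R^{n-1}\times\R$}\\
B_r,\ B_r' & \text{- balls in $\R^n$ and in $\R^{n-1}$}\\
Z_r=B_r'\times(-r,r) & \text{- a spatial cylinder}\\
Q_r=B_r\times(-r^2,r^2),\ Q_r^-=B_r\times(-r^2,0] & \text{- parabolic cylinders}\\
\nabla,\ D^2;\ \nabla',\ \Delta' & \text{- derivatives in $x$; in $x'$}\\
a_+=\max(a,0),\ a_-=\max(-a,0) & \text{- positive and negative parts}\\
\Lambda_t=\{u(\cdot,t)=0\} & \text{- the ice at time $t$}\\
\HH^k_{\rm par} & \text{- Hausdorff measure for $|x|+|t|^{1/2}$}
\end{array}
$$
In the order $|\alpha|$ of a derivative $\dd^\alpha$, time derivatives count twice. A \emph{Killing field} is a vector field $K(x)=\xi+Ax$ with $A$ skew-symmetric. It acts as the operator $K\cdot\nabla$, which commutes with $H$. We always work in a fixed compact subset of $D\times I$, and the constants $c,C>0$ may depend on this set and on $u$.

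\section{Known results and a maximum principle}
The first theorem is contained in \cite{C77,CF,Bl,LM}; see also \cite{FRS}.

\begin{thm}[First blow-up]\label{first}
The derivatives $D^2u$ and $u_t$ are locally bounded, and $u_t$ is continuous and vanishes on $\Lambda$. The set $\Sigma$ is closed. For $X\in\Sigma$ there is a quadratic form $p_X(x)\ge0$ with $\Delta p_X=1$, depending continuously on $X$, such that
$$
\sup_{Q_r^-}|u(X+\cdot)-p_X|=o(r^2)\quad\text{as }r\to0,\text{ locally uniformly in }X\in\Sigma.
$$
\end{thm}

The next theorem is a consequence of the frequency formula in \cite[Sections 5 and 6]{FRS}.

\begin{thm}[Second blow-up]\label{second}
Let $0\in\Sigma$, $p_0=\frac12x_n^2$ and $w=u-p_0$. There are $\lambda\in(2,3]$ and numbers $0<N(r)\le Cr^\lambda$ with the following property. Every sequence $r\to0$ has a subsequence along which $w(rx,r^2t)/N(r)$ converges in $L^2_{\rm loc}(\R^n\times(-\infty,0])$ to a function $q\not\equiv0$ that is parabolically homogeneous of degree $\lambda$.
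\end{thm}

By a solution of the \emph{obstacle problem} we mean a function $U\ge0$ with $HU=\chi_{\{U>0\}}$. We use three elementary facts.
\begin{itemize}
\item[(E1)] If $U$ solves the obstacle problem, $V\ge0$ and $HV\le1$, then $(U-V)_+$ is sub-caloric.
\item[(E2)] If $z\le1$ is sub-caloric in $B_\sigma\times[0,T]$ and $z(\cdot,0)\le0$, then $z\le Ce^{-c\sigma^2/T}$ in $B_{3\sigma/4}\times[0,T]$.
\item[(E3)] The functions $u_t$ and $(Ku)_\pm$, for $K$ a Killing field, are sub-caloric. If $w=u-\frac12x_n^2$ satisfies $|w|\le\e r^2$ in $Q_{2r}$, then $u_t\le C\e$ and $|\nabla'u|\le C\e r$ in $Q_r$. The same holds for half cylinders.
\end{itemize}
The bounds in (E3) follow from the mean value inequality. Indeed $\iint u_t$ is controlled by $\sup|w|$, and so is the $L^2$ norm of $\nabla w$, because $wHw\ge0$.

\begin{lem}[Flat fronts]\label{flat}
There are $\e_0,c_0>0$, depending on $n$, such that the following holds. Let $U$ solve the obstacle problem in $Q_1^-$, with $U_t\ge0$ and $|U-\frac12(x_n)_+^2|\le\e\le\e_0$. Then there is a function $h(x',s,t)$, defined for $|x'|\le\frac12$, $0\le s\le\frac12$, $-\frac14\le t\le0$, such that
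$$
U(x',h(x',s,t),t)=\tfrac12s^2,\qquad \|h-s\|_{C^k}\le C_k\e\quad\text{for all }k,
$$
and $\{U>0\}=\{x_n>h(x',0,t)\}$ in $Z_{1/2}\times[-\frac14,0]$. Moreover $h(\cdot,0,t)$ extends holomorphically to the $c_0$-neighbourhood of $B'_{1/2}$ in $\mathbb C^{n-1}$, where it is bounded by $1$.
\end{lem}
\begin{proof}
This is the classical regularity theory, and we only explain the form of the estimates. We may continue $U$ past $t=0$ with frozen lateral data. By \cite{C77,KN77,CPS} the free boundary is a smooth graph in $Q^-_{7/8}$, and $U$ is smooth up to it with universal bounds. By interpolation, $U-\frac12x_n^2$ is small in $C^3$ on $\{U>0\}$. In the variables $z=(x',U_n)$ the Legendre transform $v=x_nU_n-U$ satisfies
$$
v_t=\Delta'v+1-\frac{1+|\nabla'v_n|^2}{v_{nn}}\quad\text{in }\{z_n>0\},\qquad v=0\quad\text{on }\{z_n=0\}.
$$
The difference $v-\frac12z_n^2$ is $O(\e)$ and solves a linear parabolic equation with smooth coefficients. By the Schauder estimates it is $O(\e)$ in every $C^k$. Since $x_n=v_n$ and $U=\int_0^{z_n}\zeta\, v_{nn}(z',\zeta,t)\,d\zeta$, the bounds on $h$ follow.

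Analyticity is proved in \cite{KN78}. Its uniformity can be seen from the parameter trick of \cite{An}. If $\eta$ is a cut-off function, then $v(z'+a\eta(z,t),z_n,t)$ has the same boundary data as $v$ and solves an equation depending holomorphically on $a\in\mathbb C^{n-1}$. The linearized operator is close to $H$. The implicit function theorem in $C^{2+\alpha,1+\alpha/2}$ therefore extends this family holomorphically to a ball $|a|<c_0$ of universal radius. Finally $h(x',0,t)=v_n(x',0,t)$.
\end{proof}

We call $v$ \emph{admissible} if it is continuous and super-caloric in $\Omega$, and $\liminf v\ge0$ at $\dd\Omega$. The following argument goes back to Caffarelli \cite{C78}.

\begin{lem}\label{mp}
Let $v$ be admissible. There is $c=c(n)>0$ such that:
\begin{enumerate}
\item[(a)] If $v-u\ge-cr^2$ in $\Omega\cap Q_r^-$, then $v\ge u$ in $\Omega\cap Q^-_{r/2}$.
\item[(b)] Let $N\ge2$ and $t_2-t_1\le cr^2/\log N$. If $v-u\ge-Nr^2$ in $\Omega\cap(B_r\times[t_1,t_2])$ and $v\ge u$ at time $t_1$, then $v\ge u$ in $\Omega\cap(B_{r/2}\times[t_1,t_2])$.
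\end{enumerate}
\end{lem}
\begin{proof}
For $(x^0,t^0)\in\Omega$, the function $v-u+(|x-x^0|^2+t^0-t)/(2n+1)$ is super-caloric in $\Omega$, and has non-negative lower limit at $\dd\Omega\cap\{t\le t^0\}$. The minimum principle gives (a). In (b), the function $(u-v)_+$, extended by zero to $\Lambda$, is sub-caloric. By (E2) it is at most a small multiple of $r^2$ in $B_{3r/4}$. Now apply the minimum principle in $B_{r/4}(x^0)\times[t_1,t^0]$.
\end{proof}

The bound on second differences in the next proof follows the treatment of $u_{tt}$ in \cite{FRS}. Estimates of the type \eqref{clean} play a central role in \cite{FRS,Col}.

\begin{lem}\label{semi}
Locally in $D\times I$ we have
\begin{equation}\label{semiconv}
u+|\nabla u|\le Cu_t,\qquad D^2_{x,t}u\ge-Cu_t\,{\rm Id}\qquad\text{in }\Omega .
\end{equation}
Moreover there is $L$ such that, if $X^1\in\Sigma$ and $X^2\in\Lambda$ are close to each other, then
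\begin{equation}\label{clean}
t^2-t^1\le L|x^2-x^1|^2,\qquad\text{where }X^i=(x^i,t^i).
\end{equation}
\end{lem}
\begin{proof}
The gradient $\nabla u$ is small where $u$ is small, and $u_t$ is bounded below where $u$ is not small. So Lemma \ref{mp}(a) applies to $Cu_t\pm\dd_iu$ for large $C$, which gives the first inequality. In particular $u$ is monotone in a cone of directions around the $t$-axis, and $\chi_\Omega\in BV_{\rm loc}$.

For a unit vector $\xi\in\R^{n+1}$ put $v_a=a^{-2}(u(\cdot+a\xi)+u(\cdot-a\xi)-2u)$. This function is admissible and non-negative on $\Lambda$, so $(v_a)_-$ is sub-caloric. We have $v_a=\dd_\xi z_a$, where $z_a=\int_{-1}^1(1-|s|)\dd_\xi u(\cdot+sa\xi)\,ds$. Locally and uniformly in $a$, $z_a$ is bounded and $Hz_a$ is bounded in $L^1$. By the weak $(1,1)$ estimate for the heat equation, $v_a$ is bounded in $L^{1/2}_{\rm loc}$. The local maximum principle gives $v_a\ge-C$. Lemma \ref{mp}(a), applied to $cv_a+Cu_t$ with small $c$, now yields the second inequality as $a\to0$.

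For \eqref{clean}, let $X^1=0$ and $X^2=(R\xi,\bar t)$ with $\xi\in\R^n$, $|\xi|=1$, and suppose that $\bar t>LR^2$. The cone of monotonicity gives $\bar t\le CR$. For $b\in B_1$ consider the curve
$$
x(s)=s\xi+s(R-s)b,\qquad t(s)=s\bar t/R-Ls(R-s)\ge0,\qquad 0\le s\le R .
$$
If $L$ is large and $R\le1/L$, then \eqref{semiconv} shows that $u$ is convex along the curve wherever it is positive. As $u$ vanishes at both ends, it vanishes on the curve. Hence $x(s)\in\Lambda_0$, and $p_0(\xi+Rb)=0$ for all $b\in B_1$. This is impossible.
\end{proof}

\begin{cor}\label{cone}
Near $X^0\in\Sigma$, the orthogonal projection $(x,t)\mapsto\pi x$ onto $\{p_{X^0}=0\}$ is bi-Lipschitz on $\Sigma$, with $\Sigma$ carrying the parabolic distance. For $X^1,X^2\in\Sigma$ close enough to $X^0$, the angle between $x^2-x^1$ and $\{p_{X^0}=0\}$ is as small as we like.
\end{cor}
\begin{proof}
If $X^1$ is the earlier point, then $u$ vanishes at $x^2$ at the time of $X^1$. So $p_{X^1}(x^2-x^1)=o(|x^2-x^1|^2)$. Combine this with the continuity of $p_X$ and with \eqref{clean}.
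\end{proof}

\begin{lem}\label{compact}
Let $\rho_k\to0$, $N_k=o(\rho_k^2)$ and
$$
w_k(x,t)=N_k^{-1}\left(u(Y_k+(\rho_kx,\rho_k^2t))-\tfrac12\rho_k^2x_n^2\right),
$$
where the coordinate axes may depend on $k$. If $w_k$ and $\dd_tw_k$ are locally bounded, then a subsequence converges locally uniformly to a solution of
\begin{equation}\label{thin}
Hq\le0,\qquad q\ge0\ \text{ on }\{x_n=0\},\qquad Hq=0\ \text{ outside }\{x_n=0,\ q=0\}.
\end{equation}
If $q$ and $\tilde q$ solve \eqref{thin}, then $(q-\tilde q)_+$ is sub-caloric.
\end{lem}
\begin{proof}
By \eqref{semiconv}, $\dd_{ii}w_k\ge-C\dd_tw_k$ for $i<n$. Since $Hw_k\le0$, also $\dd_{nn}w_k\le C\dd_tw_k$. So the $w_k$ are locally uniformly Lipschitz. They are caloric outside the rescaled ice, on which $w_k=-\frac12\rho_k^2x_n^2/N_k$. This gives \eqref{thin}. Finally, $q$ is caloric wherever $q>\tilde q$.
\end{proof}

\section{The separation time and some technical results}
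By Corollary \ref{cone}, $\Sigma$ is $(n-2)$-rectifiable with finite measure near every point where $p_X$ has rank at least two. From now on we therefore assume that
$$
0\in\Sigma,\qquad p_0=\tfrac12x_n^2 .
$$
Fix $\e_1$ much smaller than $\e_0$. By Theorem \ref{first} there is $\bar r>0$ such that
\begin{equation}\label{eps}
\e(Y,r):=r^{-2}\sup_{Q_{2r}^-}\left|u(Y+\cdot)-\tfrac12x_n^2\right|\le\e_1
\end{equation}
for $r\le\bar r$ and all $Y\in\Sigma$ near the origin. Only such $Y$ and $r$ are considered.

\begin{definition}
The \emph{separation time} $T(Y,r)$ is the least $T\in[0,r^2]$ such that $\frac r2e_n$ and $-\frac r2e_n$ lie in different components of $\{x\in Z_r:u(y+x,t_Y-T)>0\}$. If there is no such $T$ we put $T(Y,r)=r^2$.
\end{definition}

By \eqref{eps}, $T(Y,r)$ is non-decreasing in $r$. The next lemma is close to the analysis of cubic points in \cite{FRS,Col}. Frequencies in $(2,3)$ are excluded by a parabolic version of the argument of Franceschini and Savin \cite{FS}, and the barrier is of the kind used in \cite{FRS}.

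\begin{lem}\label{start}
As $r\to0$ we have $\sup_{Q_r}|u-\frac12x_n^2|\le Cr^3$ and $T(0,r)=o(r^2)$.
\end{lem}
\begin{proof}
Let $q$ be as in Theorem \ref{second}. By (E1), (E3) and Lemma \ref{compact}, the convergence is locally uniform, and $q$ solves \eqref{thin} and has polynomial growth. The function
$$
F(s)=\int_{\R^{n-1}}\big(q(x',s,-1)+q(x',-s,-1)\big)e^{-|x'|^2/4}\,dx'
$$
grows polynomially and solves $2F''-sF'+\lambda F=0$ for $s>0$. So it is a multiple of $H_\lambda(s/2)$, where $H_\lambda$ is the Hermite function, and
$$
H_\lambda(0)=\frac{2^\lambda\sqrt\pi}{\Gamma(\frac{1-\lambda}2)},\qquad H_\lambda'(0)=-\frac{2^{\lambda+1}\sqrt\pi}{\Gamma(-\frac\lambda2)} .
$$
By \eqref{thin}, $F(0)\ge0$, with equality only if $q=0$ on $\{x_n=0\}$. Likewise $F'(0^+)\le0$, with equality only if $Hq\equiv0$. For $2<\lambda<3$ both $H_\lambda(0)$ and $H_\lambda'(0)$ are negative. Then $F\equiv0$, and $q$ is a caloric polynomial of non-integer degree, which is absurd. Hence $\lambda=3$, and $q=0$ on $\{x_n=0\}$ since $H_3(0)=0$. We obtain $|u-\frac12x_n^2|\le Cr^3$ in $Q_r^-$ for all small $r$. As $|u-\frac12x_n^2|$ is sub-caloric, the bound extends to $Q_r$.

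Along a subsequence of any sequence $r\to0$, we now have
$$
u_r:=r^{-2}u(rx,r^2t)=\tfrac12x_n^2+r(q+o(1))\qquad\text{for }t\le0,
$$
where $q$ solves \eqref{thin} and vanishes on $\{x_n=0\}$. By odd reflection, $q=-x_ng^\pm$ in $\{\pm x_n>0\}$ for some polynomials $g^\pm$. From $Hq\le0$ we get $g^+\ge g^-$ on $\{x_n=0\}$, and \eqref{semiconv} gives $q_t\ge c|x_n|$. Hence $g^+-g^-\ge2c|t|$ on $\{x_n=0\}$.

Fix $\delta>0$. For $|z'|\le1$ let $a=\frac12(g^++g^-)(z',0,-\delta)$. In a half cylinder with top centre $(z',0,-\delta)$, of small radius independent of $z'$, we have $q\le-ax_n-\frac12c\delta|x_n|$. The function
$$
V=\left(\tfrac12-nr\right)(x_n-ra)^2+r\left(|x'-z'|^2-\delta-t\right)
$$
satisfies $V\ge0$ and $HV\le1$ there. For small $r$ it exceeds $u_r$ on the parabolic boundary. By (E1), $u_r(z',ra,-\delta)=0$. So the ice contains a continuous graph over $B_r'$ at time $-\delta r^2$, and $T(0,r)\le\delta r^2$.
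\end{proof}

We next continue the two fronts past the first hole. Translate $Y$ to the origin and let $T(Y,r)\le T\le10^{-3}r^2$. Divide the components of $Z_r\cap\{u(\cdot,-T)>0\}$ into two groups, with unions $O^\pm\ni\pm\frac r2e_n$. For $t\le-T$ the functions $U^\pm=u\chi_{O^\pm}$ solve the obstacle problem in $Z_r$. We continue each of them up to $t=0$ as a solution of the obstacle problem in $Z_r$ with frozen lateral data. The pair $U^\pm$ is called an \emph{$(r,T)$-splitting} at $Y$. By comparison,
$$
U^\pm\le u,\qquad U^\pm_t\ge0,\qquad \left|U^\pm-\tfrac12(x_n)_\pm^2\right|\le2\e(Y,r)r^2 .
$$
Lemma \ref{flat} provides functions $h^\pm$ on $\{|x'|\le\frac r2,\ 0\le s\le\frac r2,\ -\frac{r^2}4\le t\le0\}$ with
\begin{equation}\label{hbound}
U^\pm(x',\pm h^\pm(x',s,t),t)=\tfrac12s^2,\qquad|\dd^\alpha(h^\pm-s)|\le C_\alpha\e(Y,r)r^{1-|\alpha|}.
\end{equation}
We define the \emph{gap} $d$ and the \emph{middle surface} $m$ by
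$$
d(x',t)=(h^++h^-)(x',0,t),\qquad m(x',t)=\tfrac12(h^+-h^-)(x',0,t).
$$
For $t\le-T$ we have $u=U^++U^-$. At these times $h^\pm$ do not depend on the splitting, and $d\ge0$ is the true \emph{thickness}, that is, the length of the vertical section of the ice. (By \eqref{eps} at larger scales, there is no other ice nearby on the same vertical line.) For $t>-T$ the gap may be negative. From \eqref{semiconv} and $U^\pm(0)\le u(0)=0$ we get
\begin{equation}\label{speed}
d_t\le-c\quad\text{for }t\le-T,\qquad h^\pm(0,0,0)\ge0 .
\end{equation}
In particular $d>0$ for $t<-T$, so
\begin{equation}\label{nosing}
\Sigma\cap\left(Z_{r/2}\times[-\tfrac{r^2}4,-T)\right)=\emptyset .
\end{equation}

The ice survives as long as the gap is not extremely small.

\begin{lem}\label{persist}
Consider an $(r,T)$-splitting, a time $-T'\in[-T,0]$, a point $z=(z',m(z',-T'))$ and a radius $\sigma$ with $T\le c\sigma^2$. Suppose that in $B_\sigma(z)\times[-T,-T']$ the functions $U^\pm$ are described by $h^\pm$ as above, with $|\nabla_{x',s}(h^\pm-s)|$ small, and that $u_t\le\Theta\le C$ there. If
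$$
d(\cdot,-T')\ge2\ell\ \text{ in }B'_\sigma(z'),\qquad\text{where }\ell=C\Theta\sigma e^{-c\sigma^2/T},
$$
then $u(z,-T')=0$.
\end{lem}
\begin{proof}
In this cylinder $U^++U^-$ solves the obstacle problem. It equals $u$ at time $-T$ and is at least $u-\Theta T$. By (E1) and (E2), $u\le U^++U^-+C\Theta Te^{-c\sigma^2/T}$ in $B_{\sigma/2}(z)$. With $\eta=c\ell/\sigma$ put
$$
V=(1-2n\eta)\big(U^+(x+\ell e_n,t)+U^-(x-\ell e_n,t)\big)+\eta|x-z|^2 .
$$
The two translates have disjoint positivity sets, so $HV\le1$. Where $\sqrt{2U^\pm}$ is positive, it is at most $2\sigma$ and the translation increases it by at least $\ell/2$. Hence $V\ge U^++U^-+\eta|x-z|^2$. So $V\ge u$ on the parabolic boundary of $B_{\sigma/4}(z)\times[-T,-T']$, and $u(z,-T')\le V(z,-T')=0$.
\end{proof}

\begin{lem}\label{chain}
Let $r_j=8^{-j}r_0$, and let $h_j^\pm$ belong to $(r_j,T_j)$-splittings at $Y$, where $T_j=\delta_jr_j^2$ is non-increasing. Then for all $\alpha$ and $N$, on the domain of $h^\pm_{j+1}$,
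$$
|\dd^\alpha(h_{j+1}^\pm-h_j^\pm)|\le C_{\alpha,N}\,\e(Y,r_j)\,\delta_j^N\,r_j^{1-|\alpha|}.
$$
\end{lem}
\begin{proof}
The difference vanishes for $t\le-T_j$. Apply Taylor's formula in $t$ together with \eqref{hbound}.
\end{proof}

\section{The key proposition}
We now study a scale at which the separation time stops decaying. Second derivatives along rotations, which appear in Step 4, were used for the stationary problem in \cite{FRS20}.

\begin{prop}\label{key}
Given $C_0$ there are $\delta_*,c,C>0$ with the following property. Let $Y\in\Sigma$, translated to the origin, have an $(r,T)$-splitting with $T=\delta r^2$ and $r^{1/2}\le\delta\le\delta_*$. Assume that
\begin{gather}
T(Y,r/8)\ge T/200,\qquad \left|u-\tfrac12x_n^2\right|\le C_0\delta^{-2}r^3\ \text{ in }Q_{2r},\label{hyp1}\\
|\dd^\alpha h^\pm|\le C_0\ \text{ for }|\alpha|=2,\qquad|\dd^\alpha h^\pm|\le C_0\delta^2r^{2-|\alpha|}\ \text{ for }|\alpha|=3,4.\label{hyp2}
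\end{gather}
Then:
\begin{enumerate}
\item[(i)] At $(0,0)$ we have $|d|\le CT$ and $|\nabla d|\le Cr|D^2d|$, and the least eigenvalue of $D^2d$ lies in $[-C\delta,-c\delta]$.
\item[(ii)] The set $\Sigma'=\Sigma\cap(B_{r/16}\times[-T,T])$ is $(n-2)$-rectifiable, and $\HH^{n-2}_{\rm par}(\Sigma')\le Cr^{n-2}$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\rho=\sqrt T$. The symbol $o(\cdot)$ refers to $\delta\to0$. Note that $\rho\le r\le\delta^2$. By (E3),
\begin{equation}\label{crude}
u_t\le C\delta^{-2}r,\qquad|\nabla'u|\le C\delta^{-2}r^2\qquad\text{in }Q_r .
\end{equation}
After rescaling by $\rho$, a ball of radius $r/8$ has radius $\delta^{-1/2}/8$. By (E2) we therefore have the following principle.
\begin{itemize}
\item[(G)] Let $0\le z\le\delta^{-C}$ be sub-caloric in $B_{\delta^{-1/2}/8}\times[-1,C]$. Then on the ball of half the radius, $z$ is at most $o(1)$ plus the solution of the heat equation in $\R^n$ with initial value $z(\cdot,-1)$, extended by zero.
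\end{itemize}
Put $\psi^\pm=\sqrt{2U^\pm}$. Then $s=\psi^\pm(x,t)$ is the inverse of $x_n=\pm h^\pm(x',s,t)$.

\medskip\noindent{\bf Step 1: The ice is thin at singular points.} We claim that
\begin{equation}\label{thinice}
d(z',-T)\le CT\qquad\text{for all }(z,t)\in\Sigma' .
\end{equation}
At time $-T$ we have $u_t=\psi^\pm\psi^\pm_t\le C|x-z|$, since $z\in\Lambda_{-T}$. Put $t^*=(1+5L)T$. By \eqref{crude} and (G), $u_t\le C\rho$ in $B_{2\rho}(z)\times[-T,t^*]$. By \eqref{clean} this ball contains no ice at time $t^*$, so in the ball
$$
\chi_{\Lambda_{-T}}=\Delta\big(u(\cdot,t^*)-u(\cdot,-T)\big)-u_t(\cdot,t^*)+u_t(\cdot,-T).
$$
Testing with a cut-off function gives $|\Lambda_{-T}\cap B_\rho(z)|\le C\rho^{n+1}$. On the other hand $|D^2d|\le C$, so $d(\cdot,-T)\ge d(z',-T)-C\rho^2$ on half of $B'_{\rho/2}(z')$. This proves \eqref{thinice}. In particular $0\le h^\pm(0)\le CT$, by \eqref{speed}. Since $d(\cdot,-T)\ge0$ and $|d_t|\le C$, we have $d(\cdot,0)\ge-CT$, and therefore $|\nabla d(0)|\le C\rho$.

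We now rotate the coordinates so that $e_n$ bisects the upward normals of the two fronts above $x'=0$ at time $0$. Then
$$
\nabla m(0)=O(T).
$$
The angle is at most $C\min(\e_1,\delta^{-2}r)$. So the bound on $u$ in \eqref{hyp1}, as well as \eqref{hyp2}, \eqref{crude} and what we have just proved, remain true, with $h^\pm$ restricted to $|x'|,s\le r/3$. The rotation does not affect (i). Indeed, the $2$-jet of a rotated graph is a smooth function of the original $2$-jet, and the base points move by $O(T)$. Hence $d(0)$ and $\nabla d(0)$ change by bounded factors and errors $O(T)$, and $D^2d(0)$ changes by a congruence close to the identity and an error $O(\rho)=o(\delta)$.

After a further rotation in $x'$, the second order Taylor polynomial of $d(\cdot,0)$ is
$$
P(x')=d(0)+\sum_{i<n}\left(g_ix_i+\tfrac12\lambda_ix_i^2\right),\qquad|d(\cdot,0)-P|\le C\delta T\ \text{ in }B'_{r/4}.
$$
From $P\ge-CT$ in $B'_{r/4}$ and $0\le P(0)\le CT$ we obtain
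\begin{equation}\label{gl}
\lambda_i\ge-C\delta,\qquad|g_i|\le C\left(T/r+\sqrt{(\lambda_i)_+T}\right).
\end{equation}
The equation gives $|\nabla\psi^\pm|=1$ on the fronts, that is, $(h_s^\pm)^2=1+|\nabla'h^\pm|^2$ at $s=0$. Thus at the origin
\begin{equation}\label{jets}
h^\pm=O(T),\qquad\nabla'h^\pm=\tfrac12g+O(T)=O(\rho),\qquad h_s^\pm=1+O(T),\qquad\nabla'h_s^\pm=O(\rho).
\end{equation}

\medskip\noindent{\bf Step 2: The fronts have crossed.} We claim that
\begin{equation}\label{crossed}
\min_{|x'|\le r/4}P\le-cT .
\end{equation}
By \eqref{speed} and \eqref{hyp2}, $d_t\le-c$ also for $-T\le t\le0$. If \eqref{crossed} failed for a small enough constant, we would have $d(\cdot,-T/400)\ge c'T$ in $B'_{r/4}$. Apply Lemma \ref{persist} with $\sigma=r/20$ and $\Theta=C\delta^{-2}r$, for which $\ell=o(T)$. It shows that at time $-T/400$ the middle surface over $B'_{r/5}$ lies in the ice. Then $T(Y,r/8)\le T/400$, contrary to \eqref{hyp1}.

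\medskip\noindent{\bf Step 3: Some $\lambda_i$ is at most $-c\delta$.} Otherwise there is a sequence of configurations with $\delta\to0$ and $\min\lambda_i\ge-o(\delta)$. We suppress the index and pass to subsequences freely. By \eqref{crossed} and $P(0)\ge0$, one of the terms $g_ix_i+\frac12(\lambda_i)_+x_i^2$ takes a value below $-cT$ with $|x_i|\le r$. We may assume that $i=1$ and $g_1>0$. Then
\begin{equation}\label{g1}
g_1\ge cT/r,\qquad g_1^2\ge c(\lambda_1)_+T,\qquad \lambda_1\rho/g_1\to\kappa\in[0,\infty).
\end{equation}
We shall show that $u$ is monotone along a cone of vector fields near the origin, which is impossible at a singular point. Consider
$$
K=\dd_1+\sum_{j<n}m_{1j}(0)(x_j\dd_n-x_n\dd_j),\qquad v(x,t)=-\frac{2}{g_1\rho}(Ku)(\rho x,\rho^2t).
$$
We have
$$
K\psi^\pm=\frac1{h_s^\pm}\Big(-h_1^\pm\pm\sum_{j<n}m_{1j}(0)x_j+x_n\sum_{j<n}m_{1j}(0)h_j^\pm\Big).
$$
Recall that $h^\pm=\frac12d\pm m$ at $s=0$. Taylor's formula with \eqref{hyp2}, \eqref{jets} and \eqref{g1} gives
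$$
K\psi^\pm(x,-T)=-\tfrac12(g_1+\lambda_1x_1)+o(g_1)(1+|x|/\rho)^2 .
$$
Since $Ku=\psi^\pm K\psi^\pm$ at time $-T$, it follows that $|v(x,-1)|\le C(1+|x|)^3$ and
$$
v(x,-1)\to(1+\kappa x_1)|x_n|\qquad\text{locally uniformly.}
$$
By \eqref{crude} and \eqref{g1}, $|v|\le\delta^{-C}$, so $v$ is locally bounded for $-1\le t\le0$ by (G). The rescaled ice converges into $\{x_n=0\}$. Away from this plane, $v$ therefore converges locally uniformly to a caloric function $v_\infty$ with the above initial value. We claim that
\begin{equation}\label{vpos}
v_\infty\ge0\qquad\text{in }\{1+\kappa x_1>0\}.
\end{equation}

If $\kappa=0$, this follows from (G) applied to $v_-$.

If $\kappa>0$, then \eqref{g1} shows that $\lambda_1$ and $g_1/\rho$ have positive limits. Let $P_\infty(x')=\lim T^{-1}P(\rho x')$ and $G(x')=\lim\frac12D^2m(0)x'\cdot x'$. By \eqref{hyp1}, \eqref{jets} and (G), the functions $\rho^{-3}(u-\frac12x_n^2)(\rho x,\rho^2t)$ are bounded by $C(1+|x|)^3$ on compact subsets of $\R^n\times[-1,0]$. Their time derivatives are locally bounded as in Step 1. By Lemma \ref{compact} they converge to a solution $q$ of \eqref{thin}. Put
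$$
\hat q=q+x_nG(x')-\tfrac16x_n^3\Delta'G .
$$
We have added a harmonic polynomial that vanishes on $\{x_n=0\}$, so $\hat q$ also solves \eqref{thin}. By the choice of $K$, $v_\infty$ is a positive multiple of $-\dd_1\hat q$. By \eqref{jets} and Taylor's formula,
$$
\hat q(x,-1)=-\tfrac12|x_n|P_\infty(x')+F(x_n)
$$
for some function $F$. Let $a>-1/\kappa$, and let $x^a$ be the reflection of $x$ in $\{x_1=a\}$. For $x_1>a$ we have $P_\infty(x')\ge P_\infty((x^a)')$. So $(\hat q(x,t)-\hat q(x^a,t))_+$ is sub-caloric, has polynomial growth, and vanishes on the parabolic boundary of $\{x_1>a,\ t>-1\}$. It therefore vanishes there identically. Thus $\dd_1\hat q\le0$ for $x_1>-1/\kappa$, which is \eqref{vpos}.

By \eqref{vpos} and the strong maximum principle, there is a fixed $\sigma>0$ such that $v_\infty>0$ in $Q^-_{2\sigma}\setminus\{x_n=0\}$. The sub-caloric functions $v_-$ tend to zero in $L^1(Q_{2\sigma}^-)$, and hence uniformly in $Q_\sigma^-$. Also $u_\rho=\rho^{-2}u(\rho x,\rho^2t)$ tends to $\frac12x_n^2$ together with its spatial gradient. So Lemma \ref{mp}(a), for the solution $u_\rho$, applies to $Nv\pm\dd_nu_\rho$ if $N$ is large and $\delta$ is small. We conclude that $-N'Ku\ge|\dd_nu|$ in a half cylinder at the origin, for some $N'>0$. Blowing up gives $-N'\dd_1p_Y\ge|\dd_np_Y|$ in $\R^n$. As both derivatives are linear functions, $\dd_np_Y\equiv0$. This contradicts the fact that $p_Y$ is close to $\frac12x_n^2$.

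We may thus assume that $\lambda_1\le-c_1\delta$. Put $b=\max|\lambda_i|\ge c_1\delta$. Statement (i) follows from \eqref{gl}.

\medskip\noindent{\bf Step 4: Convexity along circles.} Let $X^1,X^2\in\Sigma'$ be distinct, with $X^1$ not later than $X^2$, and let $\xi=(x^2-x^1)/|x^2-x^1|$. By Corollary \ref{cone}, $|\xi_n|$ is small. We claim that
\begin{equation}\label{conecond}
\sum_{i<n}\lambda_i\xi_i^2>-\tfrac14c_1\delta .
\end{equation}
Suppose not. Consider the vectors $a\perp\xi$ with
$$
|a|<C,\qquad|a_n-D^2m(0)\xi'\cdot\xi'|<\tfrac1{20}c_1\delta .
$$
They form a non-empty open subset of $\xi^\perp$. For each such $a$, take the short circular arc from $x^1$ to $x^2$ whose curvature vector at the midpoint is $a$. It is an orbit of the Killing field $K$ with linear part $a\otimes\xi-\xi\otimes a$ that equals $\xi$ at the midpoint. In $B_{r/4}$ we have $K=\xi+O(r)$ and $(K\cdot\nabla)K=a+O(r)$. At time $-T$, \eqref{hyp2} and \eqref{jets} give
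$$
\nabla\psi^\pm=\pm e_n+O(r),\qquad D^2\psi^\pm\xi\cdot\xi=-\tfrac12\sum\lambda_i\xi_i^2\mp D^2m(0)\xi'\cdot\xi'+O(\xi_n^2+\delta^2).
$$
Hence $K\psi^\pm=\pm\xi_n+O(r)$ and $K^2\psi^\pm\ge c\delta-C\xi_n^2$. As $\psi^\pm\le Cr$, we find
$$
K^2u=(K\psi^\pm)^2+\psi^\pm K^2\psi^\pm\ge c\delta\psi^\pm\ge c\delta u/r\qquad\text{in }\Omega\cap(B_{r/4}\times\{-T\}).
$$
By \eqref{semiconv}, $K^2u\ge-Cu_t$ in $\Omega$. So $K^2u$ is admissible, and it is at least $-C\delta^{-2}r$ by \eqref{crude}. Lemma \ref{mp}(b) applies to $Cr\delta^{-1}K^2u$ with $N=C\delta^{-3}$. It gives $K^2u\ge0$ in $\Omega\cap(B_{r/8}\times[-T,T])$.

At the time of $X^1$, $u$ vanishes at both ends of the arc, and hence on all of it. As $a$ varies, the tangent directions of the arcs at $x^1$ fill an open set, and $p_{X^1}$ vanishes in all these directions. This is impossible, and \eqref{conecond} follows.

Write $x''=(x_2,\dots,x_{n-1})$. By \eqref{conecond}, $|\xi_1|\le C\sqrt{b/\delta}\,|\xi''|$. If $n=2$, this means that $\Sigma'$ is a single point. If $n\ge3$, the projection of $\Sigma'$ to $\R^{n-1}$ lies on a graph $x_1=\varphi(x'')$ with ${\rm Lip}\,\varphi\le C\sqrt{b/\delta}$. This proves (ii) when $b\le C\delta$. Otherwise $b=\lambda_i$ for some $i\ge2$, by \eqref{gl}. By \eqref{thinice} we have $P\le CT$ on $\Sigma'$, and then \eqref{gl} gives $|x_i|\le C\sqrt{T/b}=Cr\sqrt{\delta/b}$ on $\Sigma'$. The area of the graph over this slab is at most
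$$
C\sqrt{b/\delta}\cdot r\sqrt{\delta/b}\cdot r^{n-3}=Cr^{n-2}.
$$
In view of Corollary \ref{cone}, (ii) follows.
\end{proof}

\section{Unique continuation for the fronts}
We use the following standard consequence of the two-constants theorem, applied one variable at a time.
\begin{itemize}
\item[(A)] Let $f$ be holomorphic, with $|f|\le1$, in a complex ball of radius $\sigma$ with real centre. If $|f|\le\eta\le1$ on the concentric real ball of radius $c\sigma$, then $|f|\le\eta^\beta$ on the complex ball of radius $\sigma/2$, where $\beta=\beta(n,c)>0$.
\end{itemize}

\begin{prop}\label{ucp}
Suppose that $T(0,r)\le Mr^{5/2}$ for all small $r$. Let $\tilde d$ be a $C^\infty$ function near the origin of $\R^{n-1}\times\R$ that equals the thickness of the ice in $\{t<-C|x'|^{5/2}\}$. If $\tilde d(\cdot,0)$ vanishes to infinite order at $0$, then the origin is a collision point.
\end{prop}
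\begin{proof}
{\bf Step 1: The gap is exponentially small near the origin.} Let $R$ be small and $0<\theta\le MR^{5/2}$. Let $f=d(\cdot,0)$ be the gap of an $(R,\theta)$-splitting at the origin. We claim that
\begin{equation}\label{small}
|f|\le C\exp(-c\theta^{-1/10})\qquad\text{in }B'_{cR},
\end{equation}
with constants independent of $R$ and $\theta$.

Put $r_j=8^{-j}R$ and $T_j=\min(\theta,Mr_j^{5/2})$. Let $f_j$ be the gaps at time $0$ of $(r_j,T_j)$-splittings, with $f_0=f$. Two consecutive splittings agree in $Z_{r_{j+1}/2}$ for $t\le-T_j$. By (E1) and (E2) they differ by at most $C\exp(-cr_j^2/T_j)$ in $B_{r_{j+1}/4}$ at time $0$. They grow quadratically from their fronts, so $f_j-f_{j+1}$ obeys a bound of the same form in $B'_{r_{j+1}/8}$. By Lemma \ref{flat} and (A), such a bound holds in a complex polydisc of radius $cr_j$. Note that $r_j^2/T_j\ge c\theta^{-1/10}r_j^{-1/4}$.

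For $t\le-Cr_j^{5/2}$ the gap of the $j$th splitting agrees with $\tilde d$. By \eqref{hbound} and Taylor's formula in $t$, $\dd^\alpha f_j(0)\to\dd^\alpha_{x'}\tilde d(0,0)=0$ for every $\alpha$. For $|\alpha|\le k:=\theta^{-1/10}$, Cauchy's estimates therefore give
$$
\frac{|\dd^\alpha f(0)|}{\alpha!}\le C\sum_{j\ge0}(cr_j)^{-k}\exp\left(-ckr_j^{-1/4}\right)\le e^{-k},
$$
provided $R$ is small. By Lemma \ref{flat}, the terms of degree greater than $k$ in the Taylor series of $f$ contribute at most $C2^{-k}$ in $B'_{cR}$. This proves \eqref{small}.

\medskip\noindent{\bf Step 2: There are no holes before time $0$.} We spread \eqref{small} almost up to the boundary of $B_R'$, deduce a much smaller separation time, and repeat. Fix a small dimensional constant $\mu\le\frac1{10}$, and then a small $R_0$. Set
$$
\sigma_i=\frac{\mu^iR_0}{20},\qquad R_{i+1}=R_i-3\sigma_i\ge\frac{R_0}2,\qquad\theta_0=MR_0^{5/2},\qquad\theta_{i+1}=\theta_i^{1/\mu},\qquad\bar\e_i=2^{-i}C_1R_0,
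$$
where $C_1$ is independent of $R_0$. For small $R_0$, both $\sigma_i$ and $\bar\e_i$ are at least $c\theta_i^{2/5}$.

We show by induction that there are an $(R_i,\theta_i)$-splitting $U_i^\pm$ and a graph $S_i$ of small slope over $B'_{R_i}$, passing through the origin up to an error $\bar\e_i\sigma_i$, with the following property. For every $z\in S_i$ with $|z'|\le R_i-2\sigma_i$ there is a unit vector $\nu$ with $|\nu-e_n|\le C\sum_{l<i}\bar\e_l$ and
\begin{equation}\label{ind}
\left|U_i^\pm(z+x,t)-\tfrac12(x\cdot\nu)_\pm^2\right|\le\bar\e_i\sigma_i^2\qquad\text{in }Q^-_{\sigma_i}.
\end{equation}
For $i=0$ this holds by Lemma \ref{start}, with $S_0=\{x_n=0\}$ and a suitable $C_1$.

Assume it for $i$. Lemma \ref{flat}, applied at each $z$, shows that the gap $d_i$ and the middle surface $m_i$ are defined over all of $B'_{R_i-2\sigma_i}$. It also shows that $f=d_i(\cdot,0)$ is holomorphic and bounded by $1$ in a complex $c\sigma_i$-neighbourhood of this ball. We apply (A) along chains of at most $C\mu^{-i}$ balls, starting from \eqref{small}. Since $\theta_i=\theta_0^{\mu^{-i}}$, the total exponent satisfies $\beta^{C\mu^{-i}}\ge\theta_i^{1/20}$ when $R_0$ is small. Hence
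\begin{equation}\label{spread}
|f|+|\nabla f|\le C\sigma_i^{-1}\exp\left(-c\theta_i^{-1/20}\right)\le\theta_{i+1}^2\qquad\text{in }B'_{R_i-2\sigma_i}.
\end{equation}
At time $-\theta_i$ we have $\dd_td_i\le-c$, by \eqref{semiconv}. Moreover $\theta_i|\dd_t^2d_i|\le CR_0\theta_i\sigma_i^{-3}\le CR_0^{1/2}$. So $\dd_td_i\le-c/2$ up to time $0$, and \eqref{spread} gives $d_i(\cdot,-\theta_{i+1})\ge c\theta_{i+1}$.

Apply Lemma \ref{persist} with $\sigma=\sigma_i/4$, for which $\ell\le C\exp(-c\theta_i^{-1/5})$. It shows that at time $-\theta_{i+1}$ the middle surface over $B'_{R_{i+1}}$ lies in the ice. We define the $(R_{i+1},\theta_{i+1})$-splitting by taking $O^\pm$ to be the water above and below this surface. We let $S_{i+1}$ be the graph of $m_i(\cdot,0)$.

Let $z\in S_{i+1}$ with $|z'|\le R_{i+1}-2\sigma_{i+1}$, and let $\nu'$ be the normal to $S_{i+1}$ at $z$. By \eqref{spread}, both fronts pass through $z$ with normal $\nu'$, up to errors $C\theta_{i+1}^2$. Lemma \ref{flat} in the direction $\nu$ and Taylor's formula give $|\nu'-\nu|\le C\bar\e_i$ and
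$$
\left|U_i^\pm(z+x,t)-\tfrac12(x\cdot\nu')_\pm^2\right|\le C\mu\bar\e_i\sigma_{i+1}^2+C\theta_{i+1}^2\qquad\text{in }Q^-_{\sigma_{i+1}},
$$
with $C=C(n)$. The functions $U_i^\pm$ and $U_{i+1}^\pm$ agree in $B_{2\sigma_{i+1}}(z)$ for $t\le-\theta_i$. By (E2) they differ by at most $C\exp(-c\theta_i^{-1/5})$ in $B_{\sigma_{i+1}}(z)$. If $C\mu\le\frac14$, this gives \eqref{ind} for $i+1$.

We conclude that $T(0,R_0/2)\le\theta_i$ for all $i$, so $T(0,R_0/2)=0$.

\medskip\noindent{\bf Step 3: Conclusion.} Take an $(R_0/2,0)$-splitting. Near the origin and for $t\le0$, the ice is the region between two smooth graphs that are analytic in $x'$. They are disjoint for $t<0$ by \eqref{speed}. Since $U_i^\pm\le u$, \eqref{spread} shows that they coincide at $t=0$. All points of the common graph are then singular, and by \eqref{clean} no ice is left for $t>0$.
\end{proof}

\section{Proof of the main results}
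We need a known fact about zero sets, see \cite{Bar}. Let $f$ be smooth near $0\in\R^{n-1}$ and not vanish to infinite order at $0$. Then near $0$ the set $\{f=0\}$ is $(n-2)$-rectifiable and has finite $\HH^{n-2}$ measure. Indeed, it is covered by finitely many hypersurfaces $\{\dd^\alpha f=0,\ \nabla\dd^\alpha f\ne0\}$. Moreover $\dd_\xi^kf\ne0$ near $0$ for some $k$ and all $\xi$ in a suitable basis. By Rolle's theorem, lines in these directions contain at most $k$ zeros, and the area formula applies.

\begin{proof}[Proof of Theorem \ref{main1}]
It suffices to show that every point of $\Sigma\setminus\CC$ has a neighbourhood in which $\Sigma$ is countably $(n-2)$-rectifiable with finite $\HH^{n-2}_{\rm par}$ measure. Such a neighbourhood contains no collision point, so $\CC$ is then closed. It is open in $\Sigma$ by Definition \ref{defcoll}.

As before, we may assume that the point is the origin and that $p_0=\frac12x_n^2$. Let $r_j=8^{-j}r_0$, where $r_0$ is so small that $T(0,r)\le10^{-3}r^2$ for $r\le r_0$. There are two cases.

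\medskip\noindent{\bf Case 1: $T(0,r_j)r_j^{-5/2}$ is unbounded.} There are arbitrarily large $J$ such that
$$
M:=T(0,r_{J+1})r_{J+1}^{-5/2}\ge\max\Big(1,\ \max_{j\le J}T(0,r_j)r_j^{-5/2}\Big).
$$
For $j\le J$ take $(r_j,\delta_jr_j^2)$-splittings with $\delta_j=\min(10^{-3},Mr_j^{1/2})$. Put $r=r_J$ and $\delta=\delta_J$. By Lemma \ref{start}, $\delta=Mr^{1/2}\to0$ as $J\to\infty$, and $\e(0,r_j)\le Cr_j$. So \eqref{hyp1} holds, and \eqref{hbound} gives the first bound in \eqref{hyp2}. For $|\alpha|=3,4$, Lemma \ref{chain} with $N=3$ gives
$$
|\dd^\alpha h_J^\pm|\le C+Cr^{3-|\alpha|}\sum_{j<J}\frac{\min(1,M^3r_j^{3/2})}{r_j}\le CM^2r^{3-|\alpha|}=C\delta^2r^{2-|\alpha|},
$$
with $C$ independent of $J$. For large $J$, Proposition \ref{key}(ii) provides the required neighbourhood.

\medskip\noindent{\bf Case 2: $T(0,r_j)r_j^{-5/2}$ is bounded.} Choose $M\ge1$ such that $T(0,r)\le\frac M7r^{5/2}$ for all small $r$, and decrease $r_0$ so that this holds for $r\le2r_0$ and $Mr_0^{1/2}\le10^{-3}$. For $Y\in\Sigma$ near the origin let $r(Y)=r_J$, where $J$ is the largest index such that
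$$
T(Y,r_j)\le Mr_j^{5/2}\qquad\text{for all }j\le J .
$$
Put $r(Y)=0$ if the inequality holds for all $j$. For fixed $j$ and $Y$ close to $0$ we have $T(Y,r_j)\le T(0,2r_j)+|t_Y|$. Hence $r(Y)\to0$ as $Y\to0$. We restrict $Y$ to a small neighbourhood $\mathcal N$ of the origin.

For $r_j\ge r(Y)$ take $(r_j,Mr_j^{5/2})$-splittings at $Y$. By Lemma \ref{chain} with $N=2|\alpha|$, every derivative of $h_j^\pm$ is bounded independently of $j$ and $Y$. Before the splitting time the gap is the true thickness. So near the origin the thickness is smooth, with bounded derivatives of all orders, in the region
$$
t<\sup_{Y\in\Sigma\cap\mathcal N}\left(t_Y-C\max\big(|x'-y'|,r(Y)\big)^{5/2}\right).
$$
This is the subgraph of a Lipschitz function. By Stein's extension theorem, the thickness extends to a $C^\infty$ function $\tilde d$ in a full neighbourhood of the origin. By Taylor's formula in $t$, the function $\tilde d$ and the gap of the $j$th splitting at $Y$ differ by $O(r_j^N)$ at time $t_Y$, together with any fixed number of derivatives, for every $N$.

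If $r(Y)=0$, we conclude that $\tilde d(y',t_Y)=0$ and $\tilde d(x',t_Y)\ge-C|x'-y'|^{5/2}$. Hence $\nabla'\tilde d(y',t_Y)=0$. This applies to the origin, where also $\tilde d_t<0$ by \eqref{speed}. We can therefore write
$$
\tilde d(x',t)=a(x',t)\big(\tau(x')-t\big)
$$
with smooth functions $a>0$ and $\tau$, where $\tau(0)=0$. Since $0\notin\CC$, Proposition \ref{ucp} shows that $\tau$ does not vanish to infinite order at $0$. Choose a basis $\xi^1,\dots,\xi^{n-1}$ of $\R^{n-1}$ such that none of the derivatives $\dd_{\xi^l}\tau$ does. Then, near $0$,
$$
E=\bigcup_l\{\dd_{\xi^l}\tau=0\}\quad\text{is $(n-2)$-rectifiable, and}\quad\HH^{n-2}(E)<\infty .
$$
The points with $r(Y)=0$ project into $E$. By Corollary \ref{cone} they form a rectifiable set of finite measure.

Now let $r=r(Y)>0$. If $\mathcal N$ is small, Proposition \ref{key} applies with $\delta=Mr^{1/2}$. Part (i) has two consequences. The first is
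$$
|D^2\tau(y')|\ge cr^{1/2},\qquad|\nabla\tau(y')|\le Cr|D^2\tau(y')| .
$$
So for some $l$, the function $f=\dd_{\xi^l}\tau$ satisfies $|\nabla f(y')|\ge cr^{1/2}$ and $|f(y')|\le Cr|\nabla f(y')|$. As $D^2f$ is bounded, there is a constant $C_2$ such that
\begin{equation}\label{lower}
\HH^{n-2}\big(E\cap B'_{C_2r}(y')\big)\ge cr^{n-2}.
\end{equation}
The second consequence is that the least eigenvalue of $D^2_{x'}\tilde d(y',t_Y)$ is comparable to $-r(Y)^{1/2}$. By Corollary \ref{cone} this eigenvalue is a Lipschitz function of $y'$. Hence two of the balls in \eqref{lower} can intersect only if their radii are comparable.

Fix a small $c_2>0$. Proceeding in order of decreasing $r(Y)>0$, select a maximal family of points $Y_i\in\Sigma\cap\mathcal N$ with
$$
|y_i'-y_k'|\ge c_2\max\big(r(Y_i),r(Y_k)\big)\qquad\text{for }i\ne k .
$$
The balls $B'_{C_2r(Y_i)}(y_i')$ then have bounded overlap, and \eqref{lower} gives
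\begin{equation}\label{pack}
\sum_ir(Y_i)^{n-2}\le C\,\HH^{n-2}(E)<\infty .
\end{equation}
For every $Y\in\Sigma\cap\mathcal N$ with $r(Y)>0$ there is $i$ such that $r(Y)\le r:=r(Y_i)$ and $|y'-y_i'|<c_2r$. If $c_2$ is small, Corollary \ref{cone} gives $|y-y_i|<r/16$ and $|t_Y-t_{Y_i}|\le r^2/4$. Both points have $(r,Mr^{5/2})$-splittings, so \eqref{nosing}, used at each of them, improves this to $|t_Y-t_{Y_i}|\le Mr^{5/2}$. Thus $Y$ belongs to the set $\Sigma'$ of Proposition \ref{key} at $Y_i$. Part (ii) of that proposition and \eqref{pack} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Near each of its points, $\CC$ is an analytic hypersurface contained in one time slice. Since $\CC$ is closed by Theorem \ref{main1}, the first statement follows.

Suppose that $D$ is simply connected, and let $S\times\{t\}$ be a component of $\CC$. By the Jordan--Brouwer separation theorem, the two sides of $S$ lie in different components of $D\setminus S$. We have $S\subset\Lambda_t$, and there is water on both sides of $S$ at time $t$. So $\{u(\cdot,t)>0\}$ is not connected. This proves the second statement.
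\end{proof}

\end{document}
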